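\documentclass[reqno, 11pt, a4paper, oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ej}[teo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ss}{\mathcal{S}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\li}{li}

\title{Primitive roots modulo inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

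\begin{abstract}
We prove that if a monic $f \in \Z[X]$ of degree $n \ge 2$ is irreducible modulo some prime, then for all but finitely many integers $j$ the polynomial $f(X+j)$ is primitive modulo infinitely many primes. This comes from a form of Artin's conjecture for inert primes that holds in every number field with a bounded number of exceptions. For $n \ge 3$ no case seems to have been known, even under the Generalized Riemann Hypothesis (GRH). The method also gives, under GRH, the Lang--Trotter conjecture on primitive points for subgroups of large rank in abelian varieties of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

This note is about the group that a few fixed algebraic numbers, or a few fixed points of an algebraic group, generate modulo a varying prime. The model question is Artin's conjecture that an integer which is neither $-1$ nor a square is a primitive root modulo infinitely many primes. Hooley \cite{Ho} deduced it from GRH. Unconditionally, Gupta and Murty \cite{GM1} found a finite set of integers for one of which it holds, Heath-Brown \cite{HB1} showed that it fails for at most two prime bases, and a recent preprint \cite{O}, which we do not use, announces it for every admissible integer base. Hooley's theorem extends to number fields (see \cite{Le}), but these extensions count prime ideals by their norm and therefore only detect those of residue degree one. Our interest is in the opposite case.

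\begin{defi}[Index and independence]
Let $K$ be a number field of degree $n$. A rational prime $p$ is \emph{inert} if $p\OK$ is a prime ideal. If $a \in K^*$ is a unit at such a $p$, its \emph{index} modulo $p$ is the index of the subgroup it generates in the cyclic group $(\OK/p)^*$ of order $p^n-1$, and $a$ is a \emph{primitive root} if this index is $1$. Elements $a_1,\ldots,a_r \in K^*$ are \emph{independent} if their $nr$ images under the embeddings of $K$ in $\overline{\Q}$ are multiplicatively independent.
\end{defi}

One expects an element with no evident obstruction to be a primitive root modulo infinitely many inert primes. For $n=2$ this was studied by Roskam \cite{R2} under GRH, and Cohen \cite{Co} showed unconditionally that suitable finite sets contain an element of order at least $(p^2-1)/24$ for infinitely many inert $p$. For $n \ge 3$ the problem appears in Roskam's work on prime divisors of linear recurrences \cite{R1}. As far as we know, it has remained open, even under GRH, whether there is a single such element in a single field of degree at least three.

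The question can be put in elementary terms. A monic $f \in \Z[X]$ of degree $n$ is \emph{primitive} modulo $p$ if it is irreducible modulo $p$ and its roots generate $\F_{p^n}^*$. The nonzero solutions modulo $p$ of the associated linear recurrence then have the maximal period $p^n-1$. Can a fixed polynomial of degree at least three be primitive modulo infinitely many primes? The answer is yes in every degree.

\begin{teo}
\label{poly}
Let $f \in \Z[X]$ be monic of degree $n \ge 2$ and irreducible modulo some prime. Then, for all but finitely many $j \in \Z$, the polynomial $f(X+j)$ is primitive modulo infinitely many primes.
\end{teo}

The irreducibility hypothesis is necessary, and exceptional values of $j$ do occur (Example \ref{obstructions}). We deduce this result from an analogue for inert primes of the theorems of Gupta--Murty and Heath-Brown.

\begin{teo}
\label{inert}
For every number field $K$ of degree $n \ge 2$ there are positive integers $C$ and $M$ with the following property. Let $a_1,\ldots,a_C \in K^*$ be independent, and suppose that each of them has index prime to $M$ modulo infinitely many inert primes. Then one of them is a primitive root modulo infinitely many inert primes.
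\end{teo}

The condition involving $M$ is a necessary one, and it can be tested in a finite Galois group (Lemma \ref{good}). Thus the expected statement fails for fewer than $C$ members of any independent set. As in \cite{GM1,HB1}, the proof does not identify the exceptions, so the conjecture for a prescribed element remains open.

The same difficulty arises for abelian varieties. Given a subgroup $\Gamma \subseteq A(k)$, write $\Gamma_\p$ for its reduction modulo a prime $\p$. Lang and Trotter \cite{LT} conjectured a density for the primes with $\Gamma_\p = A(\F_\p)$ when $A$ is an elliptic curve, and Gupta and Murty \cite{GM2} established it over $\Q$, under GRH, when $\Gamma$ has rank at least $18$. In dimension $g \ge 2$, the results we know of concern the weaker property that $A(\F_\p)/\Gamma_\p$ has at most $2g-1$ cyclic factors (see \cite{Vi}). We extend the theorem of Gupta and Murty to every dimension.

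\begin{teo}
\label{abelian}
Assume GRH for Dedekind zeta functions. Let $A$ be an abelian variety of dimension $g$ over a number field $k$, and let $\Gamma \subseteq A(k)$ be a subgroup containing $40g^4$ points that are linearly independent over $\End(A_{\overline{k}})$. Let $\Delta(y)$ be the density of the primes $\p$ for which $[A(\F_\p):\Gamma_\p]$ has no prime factor $\ell \le y$. Then the primes with $\Gamma_\p=A(\F_\p)$ have natural density $\lim_{y \to \infty} \Delta(y)$. This limit is positive unless $\Delta(y)=0$ for some $y$.
\end{teo}

In both problems, a sieve or the Chebotarev theorem deals with the prime factors of the index up to a small power of $p$, and the larger ones have to be ruled out by a lower bound for the size of the subgroup. The classical counting argument \cite{Ma,GM2,EM,AG} shows that a group of rank $r$ has, modulo most primes, at least about $p^{r/(r+1)}$ elements in the multiplicative case and $p^{r/(r+2)}$ on an abelian variety. However large $r$ is, these bounds stay below $p$, whereas the ambient group has about $p^n$ or $p^g$ elements. The following unconditional estimate removes this barrier.

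\begin{teo}
\label{size}
Let $k \subseteq \mathbb{C}$ be a number field. Let $G$ be either $\Gm^g$, in which case we put $\rho=1$, or an abelian variety of dimension $g$ over $k$, in which case we put $\rho=2$. Let $\Gamma \subseteq G(k)$ be free of rank $r \ge 1$, and suppose that $\Gamma$ meets every proper algebraic subgroup of $G_{\mathbb{C}}$ trivially. Then, for $T \ge 1$,
$$ \sum_{\p \,:\, |\Gamma_\p| \le T} \log \Nm\p \ll_{k,G,\Gamma} T^{\frac{1}{g}+\frac{\rho}{r}}. $$
\end{teo}

Here $\p$ runs over the primes of good reduction or, for $\Gm^g$, over those at which all coordinates of the points of $\Gamma$ are units. It follows that, for every $\varepsilon>0$ and all $\p$ outside a set of density zero,
\begin{equation}
\label{almostall}
|\Gamma_\p| \ge (\Nm\p)^{\frac{gr}{r+\rho g}-\varepsilon}.
\end{equation}
The exponent approaches the full dimension $g$ as $r$ grows.

To prove Theorem \ref{size} we play two statements against each other. If $\Gamma_\p$ is small for many $\p$, then a large box in $\Gamma$ occupies few residue classes, and this forces it onto a hypersurface of low degree. For subsets of $\Z^d$ this principle is a theorem of Walsh \cite{W}, which has antecedents in Gallagher's larger sieve \cite{Ga} and in the work of Helfgott and Venkatesh \cite{HV}. We prove the variant we need with a determinant, in the manner of Heath-Brown \cite{HB2} and Salberger \cite{Sa}. On the other hand, the zero estimates of transcendence theory \cite{MW,Ph} say that such a box lies on no hypersurface of low degree. Once Theorem \ref{size} is available, Theorem \ref{inert} follows the sieve and pigeonhole scheme of \cite{GM1,HB1}, and Theorem \ref{abelian} follows the scheme of \cite{Ho,GM2}.

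Section \ref{examples} illustrates the statements and their hypotheses. Theorem \ref{size} is proved in Section \ref{pfsize}, Theorems \ref{inert} and \ref{poly} in Section \ref{pfinert}, and Theorem \ref{abelian} in Section \ref{pfabelian}. GRH is assumed only in the last of these.

\section{Some examples}
\label{examples}

\begin{ej}[Obstructions]
\label{obstructions}
If $p$ is inert and $a$ is a unit at $p$, then
\begin{equation}
\label{norm}
a^{(p^n-1)/(p-1)} \equiv \Nm a \pmod p,
\end{equation}
where $\Nm a$ is the norm to $\Q$. An element whose norm is a square is therefore a square modulo every large inert prime, and the condition involving $M$ in Theorem \ref{inert} cannot be omitted. Units, and elements with a power in a proper subfield, are not primitive roots modulo large inert primes either. For $f=X^3-2$, which is irreducible modulo $7$, this shows that $j=0$ and $j=1$ are exceptions in Theorem \ref{poly}.
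\end{ej}

\begin{ej}[Prime elements]
Suppose that $K$ has an inert prime. Then, for all but finitely many primes $q$, every $a \in \OK$ of norm $\pm q$ is a primitive root modulo infinitely many inert primes. This is the direct analogue of Heath-Brown's theorem on prime bases. Indeed, for large $q$ the Galois closure of $K$ does not contain $\sqrt{\pm q}$, so by the Chebotarev theorem $\Nm a$ is a quadratic nonresidue modulo infinitely many inert primes. Lemma \ref{marks} below then shows that elements of this kind, attached to distinct large primes $q$, satisfy the hypotheses of Theorem \ref{inert}.
\end{ej}

\begin{ej}[The exponent in Theorem \ref{size}]
Since $|G(\F_\p)| \ll (\Nm\p)^g$, the sum in Theorem \ref{size} is $\gg T^{1/g}$ for large $T$, so the term $1/g$ cannot be lowered. Some condition on algebraic subgroups is also needed: if $\Gamma$ lies in the diagonal of $\Gm^g$, the sum is $\gg T$ whatever the rank. For $g=1$ we recover the classical exponents. For a point of infinite order on a geometrically simple abelian variety, \eqref{almostall} replaces the classical exponent $1/3$ by $g/(2g+1)$.
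\end{ej}

\begin{ej}[Subgroups of abelian varieties]
A nonzero abelian variety has infinite rank over $\overline{\Q}$ \cite{FJ}. Applying this to the simple factors of $A$, we see that groups $\Gamma$ as in Theorem \ref{abelian} exist over a suitable finite extension of $k$. The alternative $\Delta(y)=0$ does occur. If $A(k)$ has a point of prime order $\ell$ and $\Gamma \subseteq \ell A(k)$, then $\ell$ divides the index for all but finitely many $\p$.
\end{ej}

\section{The proof of Theorem \ref{size}}
\label{pfsize}

\subsection{Notation}

The letters $p,q,\ell$ denote rational primes. Implied constants may depend on the fields, groups and elements that have been fixed, but never on $T$, $x$, $y$ or $\ell$. We write $\zeta_m$ for a primitive $m$-th root of unity and $\mu_m$ for the group it generates. The absolute values $|\cdot|_v$ of a number field $k$ are normalized so that a uniformizer at $\p$ has absolute value $1/\Nm\p$ and the product formula holds. For $u \in k^{s+1}$ we put $\|u\|_v=\max_i |u_i|_v$. The height of the corresponding point of $\PP^s(k)$ is $h(u)=\sum_v \log \|u\|_v$.

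\subsection{Proof of Theorem \ref{size}}

We start with the statement that few residue classes force a hypersurface. In \cite{W} the hypersurface contains most of the set and the primes fill an interval. Here we need the whole set, an arbitrary collection of primes and an ambient variety.

\begin{prop}
\label{hyper}
Let $X \subseteq \PP^s$ be a geometrically integral variety of dimension $g$ over $k$. Let $T \ge 1$ and $D$ be integers with $D^g \ge 2T g!$, and let $S \subseteq X(k)$ consist of points of height at most $Y$. Let $\mathcal{P}$ be a set of primes such that, for each $\p \in \mathcal{P}$, the image of $S$ in $\PP^s(\F_\p)$ has at most $T$ elements. Then either some form of degree $D$ vanishes on $S$ but not on $X$, or
\begin{equation}
\label{hyperbound}
\sum_{\p \in \mathcal{P}} \log \Nm\p \le 2DY + 2[k:\Q]\log(2T).
\end{equation}
\end{prop}

\begin{proof}
Some $g+1$ of the coordinates are algebraically independent on the cone over $X$. Since $\binom{D+g}{g} \ge D^g/g! \ge 2T$, we can choose monomials $m_1,\ldots,m_{2T}$ of degree $D$ that are linearly independent on $X$. If the first alternative fails, they are linearly independent on $S$. Hence there are points of $S$, with coordinate vectors $u_1,\ldots,u_{2T}$, for which
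$$ \Theta = \det\big(m_j(u_i)\big)_{1 \le i,j \le 2T} \neq 0. $$
For each place $v$ consider
$$ \theta_v = |\Theta|_v \prod_{i=1}^{2T} \|u_i\|_v^{-D}, $$
which does not change when the $u_i$ are rescaled. At finite places $\theta_v \le 1$, and the product of the $\theta_v$ over the infinite places is at most $((2T)!)^{[k:\Q]}$.

If $\p \in \mathcal{P}$, rescale so that $\|u_i\|_\p=1$ for all $i$. Points with the same reduction give rows that are proportional modulo $\p$, so the matrix has rank at most $T$ modulo $\p$. By the Smith normal form, $\theta_\p \le (\Nm\p)^{-T}$. The product formula now gives
$$ -2TDY \le -D\sum_i h(u_i) = \sum_v \log\theta_v \le 2T[k:\Q]\log(2T) - T\sum_{\p \in \mathcal{P}} \log \Nm\p, $$
which is \eqref{hyperbound}.
\end{proof}

To exclude the first alternative we use Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}, in the case without multiplicities.

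\begin{lema}[Zero estimate]
\label{zero}
Let $G$ be a connected commutative algebraic group of dimension $g$ over $\mathbb{C}$, embedded as a locally closed subvariety of $\PP^s$. There is a constant $c \ge 1$ with the following property. Let $\Sigma \subseteq G(\mathbb{C})$ be a finite set containing $0$, and suppose that a form of degree $D \ge 1$ vanishes on the $g$-fold sumset $\Sigma+\cdots+\Sigma$ but not on $G$. Then there is a connected algebraic subgroup $H \neq G$ such that $\Sigma$ meets at most $cD^{g-\dim H}$ cosets of $H$.
\end{lema}

We can now prove Theorem \ref{size}. We may assume that $T$ is an integer, and we write $G$ additively. Embed $\Gm^g$ in $\PP^g$ in the usual way or, in the abelian case, fix a projective embedding of $G$ over $k$. Let $X$ be the closure of $G$. For all but finitely many $\p$, two points of $\Gamma$ with the same image in $\Gamma_\p$ have the same reduction in projective space. The remaining primes contribute $O(1)$ to the sum and may be ignored.

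Let $\gamma_1,\ldots,\gamma_r$ be a basis of $\Gamma$, and put
$$ \Gamma(L)=\{ e_1\gamma_1+\cdots+e_r\gamma_r : e_i \in \Z,\ 0 \le e_i \le L \}. $$
With $c$ as in Lemma \ref{zero}, choose
$$ D=\lceil (2Tg!)^{1/g} \rceil \ll T^{1/g}, \qquad L=\lfloor (cD^g)^{1/r} \rfloor \ll T^{1/r}. $$
By hypothesis, the $(L+1)^r>cD^g$ points of $\Gamma(L)$ lie in distinct cosets of every proper algebraic subgroup. So by Lemma \ref{zero}, a form of degree $D$ that vanishes on $S=\Gamma(gL)$ must vanish on $X$.

The points of $S$ have height $\ll L^{\rho}$. For $\Gm^g$ this is immediate. On an abelian variety the height is, up to a bounded function, the sum of a quadratic and a linear form. Applying Proposition \ref{hyper} to the primes with $|\Gamma_\p| \le T$, we obtain
$$ \sum_{\p \,:\, |\Gamma_\p| \le T} \log \Nm\p \ll DL^{\rho}+\log(2T) \ll T^{\frac1g+\frac{\rho}{r}}. $$
This proves the theorem. \qed

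\section{The proof of Theorems \ref{inert} and \ref{poly}}
\label{pfinert}

\subsection{The conditions at small primes}

Let $\Kt \supseteq K$ be the Galois closure of $K$, and let $t$ be the number of roots of unity in $\Kt$. Fix an integer
\begin{equation}
\label{w}
w \ge n+2nt^n
\end{equation}
that is larger than every prime ramified in $\Kt$, and put
$$ M=\prod_{\ell \le w} \ell, \qquad B=\Kt(\zeta_M), \qquad d=n!\,M^{n+1}. $$
This is the $M$ of Theorem \ref{inert}. For $a \in K^*$, let $F_a$ be the field obtained from $B$ by adjoining the $M$-th roots of all the conjugates of $a$. It is Galois over $\Q$, of degree at most $d$.

We call $\sigma \in \Gal(F_a/\Q)$ \emph{good} if it permutes the $n$ embeddings of $K$ in a single cycle and if, for every $\ell \le w$, the automorphism $\sigma^n$ moves some $\ell$-th root of $a$.

\begin{lema}
\label{good}
Let $p>w$ be unramified in $F_a$, and suppose that $a$ is a unit at the primes above $p$. Let $\sigma$ be the Frobenius element of any prime $\mathfrak{P}$ of $F_a$ above $p$. Then $\sigma$ is good if and only if $p$ is inert and the index of $a$ modulo $p$ is prime to $M$.
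\end{lema}

\begin{proof}
The prime $p$ is inert exactly when $\sigma$ acts as an $n$-cycle, and in that case $\sigma^n$ is the Frobenius element of $\mathfrak{P}$ over $K$. A prime $\ell \le w$ divides the index if and only if $\ell \mid p^n-1$ and $a$ is an $\ell$-th power in $\OK/p$. This says that $X^\ell-a$ splits completely over $\OK/p$. Its roots are distinct modulo $\mathfrak{P}$, so this happens if and only if $\sigma^n$ fixes all of them.
\end{proof}

By the Chebotarev theorem, $a$ has index prime to $M$ modulo infinitely many inert primes if and only if $\Gal(F_a/\Q)$ has a good element. We call such an $a$ \emph{admissible}.

\subsection{Proof of Theorem \ref{inert}}

We will look at primes $p$ for which $p^n-1$ has no prime factor of intermediate size. Let
$$ \nu(\ell)=\frac{\gcd(n,\ell-1)}{\ell-1} $$
be the proportion of units modulo $\ell$ that are $n$-th roots of $1$. For $\ell>w$ we have $\nu(\ell) \le n/(\ell-1) \le 1/2$. Given $\delta>0$ and a large $x$, put
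$$ V=\prod_{w<\ell<x^\delta} (1-\nu(\ell)) \gg (\log x)^{-n}. $$
Let $\Ss$ be the set of primes $p \le x$ such that $p^n-1$ has no prime factor in $(w,x^\delta)$. Let $\Ss_a$ be the set of inert $p \in \Ss$ at which $a$ is a unit of index prime to $M$. We need $\Ss_a$ to fill a proportion of $\Ss$ that does not depend on $a$.

\begin{prop}
\label{sifted}
There is $\delta \in (0,1)$, depending only on $K$, such that for every admissible $a$ and all $x$ sufficiently large in terms of $a$,
$$ |\Ss| \le 2V\pi(x), \qquad |\Ss_a| \ge \frac{V\pi(x)}{5d}. $$
\end{prop}

The analytic input is the Bombieri--Vinogradov theorem of Murty and Murty \cite[Theorem 7.3]{MM}. Let $F/\Q$ be Galois with group $\mathcal{G}$, and let $\CC$ be a conjugacy class that meets an abelian subgroup of index $d'$. Let $\pi_\CC(x;m,b)$ count the primes $p \le x$ with Frobenius class $\CC$ and $p \equiv b \pmod m$. Then, for every $\vartheta<1/\max(d'-2,2)$ and every $J>0$,
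\begin{equation}
\label{BV}
\sum_{\substack{m \le x^{\vartheta} \\ F \cap \Q(\zeta_m)=\Q}} E_m \ll \frac{x}{(\log x)^J}, \qquad E_m=\max_{(b,m)=1}\left| \pi_\CC(x;m,b)-\frac{|\CC|}{|\mathcal{G}|}\frac{\pi(x)}{\varphi(m)} \right|.
\end{equation}

\begin{lema}
\label{sieve}
There is $\delta \in (0,1)$, depending only on $n$ and $d$, with the following property. Let $Q$ be a positive integer, and let $F/\Q$ be a finite Galois extension with group $\mathcal{G}$ that is unramified at the primes not dividing $MQ$. Let $\CC$ be a union of conjugacy classes, each of which meets an abelian subgroup of index at most $d$. Then, for large $x$, the number of primes $p \le x$ with Frobenius class in $\CC$, and with $\ell \nmid p^n-1$ for every $\ell \in (w,x^\delta)$ not dividing $Q$, lies between $1/2$ and $2$ times
$$ \frac{|\CC|}{|\mathcal{G}|}\,\pi(x) \prod_{\substack{w<\ell<x^\delta \\ \ell \nmid Q}} (1-\nu(\ell)). $$
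\end{lema}

\begin{proof}
We may assume that $\CC$ is a single class, so that \eqref{BV} holds with $\vartheta=1/(3d)$. Let $m$ be squarefree and prime to $MQ$. Then $F \cap \Q(\zeta_m)$ is unramified at every prime, so it is $\Q$. The condition $m \mid p^n-1$ puts $p$ in one of $\varphi(m)\nu(m) \le n^{\omega(m)}$ reduced classes, where $\nu$ is extended multiplicatively. We thus have a sieve problem with density function $\nu$ and remainders at most $n^{\omega(m)}E_m$.

By Mertens' estimate, $\nu$ satisfies the sieve hypothesis of dimension $n$, with a constant depending only on $n$. The fundamental lemma \cite[Lemma 6.3]{IK} therefore provides $s=s(n)>1$ such that, for $\delta=\vartheta/s$, there are upper and lower bound sieve weights of level $x^\vartheta$, bounded by $1$, whose main terms lie between $2/3$ and $4/3$ times the displayed quantity.

Since $E_m \ll x/m$, the Cauchy--Schwarz inequality and \eqref{BV} bound the total remainder by
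$$ \sum_m n^{\omega(m)}E_m \ll \Big( x\sum_m \frac{n^{2\omega(m)}}{m} \Big)^{1/2} \Big( \sum_m E_m \Big)^{1/2} \ll x(\log x)^{(n^2-J)/2}, $$
where $m \le x^{\vartheta}$ runs over the squarefree integers prime to $MQ$. This is negligible when $J$ is large.
\end{proof}

The primes $q>w$ that ramify in $F_a$ need separate treatment, because the class of $p$ modulo $q$ may be correlated with its Frobenius class in $F_a$. The next lemma shows that this costs only a constant factor.

\begin{lema}
\label{entangle}
Let $Q$ be a product of distinct primes larger than $w$, and let $\sigma \in \Gal(F_a/\Q)$. Among the extensions $\sigma'$ of $\sigma$ to $F_a(\zeta_Q)$, those with $(\sigma')^n(\zeta_q) \neq \zeta_q$ for all $q \mid Q$ form a proportion at least $\frac12\prod_{q \mid Q}(1-\nu(q))$.
\end{lema}

\begin{proof}
Let $E=F_a \cap \Q(\zeta_Q)$. We first show that $[E:\Q] \le t^n$. No prime ramifies in both $E$ and $B$, so $E \cap B=\Q$, and $U=\Gal(F_a/B)$ maps onto $\Gal(E/\Q)$. By Kummer theory $U$ embeds in $\mu_M^n$, so it is generated by $n$ elements.

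If $\gamma \in \Gal(F_a/\Kt)$ sends $\zeta_M$ to $\zeta_M^b$, then $\gamma u \gamma^{-1}=u^b$ for all $u \in U$. Let $m \mid M$ be the order of the image of $u$ in the abelian group $\Gal(E/\Q)$. Then $b \equiv 1 \pmod m$ for every such $\gamma$. Hence $\zeta_m \in \Kt$ and $m \mid t$, which proves the bound.

The extensions of $\sigma$ correspond to the $\varphi(Q)/[E:\Q]$ classes $b \in (\Z/Q\Z)^*$ that act on $E$ as $\sigma$ does. View the characters $\chi$ of $\Gal(E/\Q)$ as Dirichlet characters $\prod_{q \mid Q}\chi_q$ modulo $Q$. The number of extensions with the required property is
$$ \frac{1}{[E:\Q]} \sum_{\chi} \overline{\chi}(\sigma) \prod_{q \mid Q} \ \sum_{\substack{b \in (\Z/q\Z)^* \\ b^n \neq 1}} \chi_q(b). $$
For the principal character the product equals $\Pi=\varphi(Q)\prod_{q \mid Q}(1-\nu(q))$. If $\chi_q$ is not principal, the inner sum has absolute value at most $n$, while for the principal character it is at least $w-n$. By \eqref{w}, each of the other $\chi$ therefore contributes at most $\Pi/(2t^n)$ in absolute value. There are fewer than $t^n$ of them, and the lemma follows.
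\end{proof}

\begin{proof}[Proof of Proposition \ref{sifted}]
Take $\delta$ from Lemma \ref{sieve}. The upper bound is the case $F=\Q$, $Q=1$ of that lemma.

For the lower bound, let $Q$ be the product of the primes $q>w$ that ramify in $F_a$. Put $F=F_a(\zeta_Q)$ and $\mathcal{G}=\Gal(F/\Q)$. The subgroup $\Gal(F/F_a)$ is central in $\mathcal{G}$ and has index at most $d$, so every element of $\mathcal{G}$ lies in an abelian subgroup of index at most $d$.

Fix a good $\sigma \in \Gal(F_a/\Q)$, and let $\CC$ be the union of the conjugacy classes of the extensions $\sigma'$ counted in Lemma \ref{entangle}. Then
$$ \frac{|\CC|}{|\mathcal{G}|} \ge \frac{1}{2d}\prod_{q \mid Q}(1-\nu(q)). $$
A large prime $p$ with Frobenius class in $\CC$ satisfies $(p^n-1,Q)=1$. By Lemma \ref{good} it is inert, and the index of $a$ modulo $p$ is prime to $M$. Once $x^\delta>Q$, Lemma \ref{sieve} gives $|\Ss_a| \ge V\pi(x)/(4d)-O(1)$, which suffices.
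\end{proof}

We now finish the proof of Theorem \ref{inert}. Set
$$ r=\lceil 2n^2/\delta \rceil, \qquad R=r\lceil n/\delta \rceil, \qquad C=5d(2R+1). $$
These depend only on $K$. Let $a_1,\ldots,a_C$ be independent and admissible, and suppose that each of them is a primitive root modulo only finitely many inert primes.

For $p \in \Ss$, let $m(p)$ be the number of $i$ with $p \in \Ss_{a_i}$. By Proposition \ref{sifted}, for large $x$,
$$ \sum_{p \in \Ss} m(p) \ge (2R+1)V\pi(x), \qquad \sum_{\substack{p \in \Ss \\ m(p)<R}} m(p) \le 2RV\pi(x). $$
As $m(p) \le C$, it follows that
\begin{equation}
\label{many}
|\{ p \in \Ss : m(p) \ge R \}| \ge \frac{V\pi(x)}{C} \gg \frac{x}{(\log x)^{n+1}}.
\end{equation}

Take such a $p$, other than the finitely many modulo which some $a_i$ is a primitive root. If $p \in \Ss_{a_i}$, the index of $a_i$ exceeds $1$, is prime to $M$ and divides $p^n-1$. So it has a prime factor $\ell \ge x^\delta$. The number $p^n-1$ has fewer than $n/\delta$ prime factors of this size. Hence a single $\ell \ge x^\delta$ divides the index of $a_i$ for all $i$ in some set $I \subseteq \{1,\ldots,C\}$ of size $r$. Since $(\OK/p)^*$ is cyclic, these $a_i$ all lie in its subgroup of index $\ell$. They therefore generate a group of order at most $x^{n-\delta}$ modulo $p$.

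Let $\iota_1,\ldots,\iota_n$ be the embeddings of $K$ in $\Kt$. Let $\Gamma_I \subseteq \Gm^n(\Kt)$ be generated by the points $(\iota_1(a_i),\ldots,\iota_n(a_i))$ with $i \in I$. Every proper algebraic subgroup of $\Gm^n$ lies in the kernel of a nontrivial character. By independence, $\Gamma_I$ is thus free of rank $r$ and meets each such subgroup trivially. An element of $K$ that is congruent to $1$ modulo $p$ has all its conjugates congruent to $1$ modulo each prime of $\Kt$ above $p$. So the reduction of $\Gamma_I$ at such a prime has at most $x^{n-\delta}$ elements.

There are boundedly many sets $I$, and Theorem \ref{size} bounds the left side of \eqref{many} by
$$ O\big( x^{(n-\delta)(\frac1n+\frac1r)} \big) = O\big( x^{1-\frac{\delta}{2n}} \big). $$
This contradicts \eqref{many} for large $x$. \qed

\subsection{Proof of Theorem \ref{poly}}

We need a practical way of checking the hypotheses of Theorem \ref{inert}. Say that a prime $q>w$ \emph{marks} a nonzero $a \in \OK$ if exactly one prime of $K$ above $q$ divides $a$, and that prime has residue degree one.

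\begin{lema}
\label{marks}
\textup{(i)} Suppose that $a_i$ is marked by $q_i$ and that $q_i \nmid \Nm(a_1\cdots a_{i-1})$, for $1 \le i \le C$. Then $a_1,\ldots,a_C$ are independent.

\textup{(ii)} A nonzero $a \in \OK$ is admissible if it satisfies the following two conditions.
\begin{itemize}
\item[(a)] For every odd $\ell \le w$, it is marked by a prime $q$ with $\ell \nmid v_q(\Nm a)$.
\item[(b)] $\Nm a$ is a quadratic nonresidue modulo infinitely many inert primes.
\end{itemize}
\end{lema}

\begin{proof}
Suppose that $q$ marks $a$, and let $\mathfrak{q}$ be the prime above $q$ that divides $a$. Note that $q$ is unramified in $B$ and that $\mathfrak{q}$ has local degree one. So for a prime $\mathfrak{Q}$ of $B$ above $q$, exactly one embedding $\iota_s$ pulls $\mathfrak{Q}$ back to $\mathfrak{q}$. The Galois group permutes the embeddings transitively. Hence, for every $s$ there is a $\mathfrak{Q}$ above $q$ with
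\begin{equation}
\label{val}
v_{\mathfrak{Q}}(\iota_s(a))=v_q(\Nm a)>0, \qquad v_{\mathfrak{Q}}(\iota_{s'}(a))=0 \quad (s' \neq s).
\end{equation}
Given a nontrivial multiplicative relation among the $\iota_s(a_i)$, take the largest $i$ that occurs and apply \eqref{val} to $a_i$ and $q_i$. This gives a contradiction and proves (i).

For (ii), let $\sigma_0 \in \Gal(F_a/\Q)$ be a Frobenius element at a large prime as in (b). It acts as an $n$-cycle. By \eqref{norm}, $a$ is not a square modulo this prime, so $\sigma_0^n$ moves $\sqrt{a}$.

Put $M'=M/2$, and let $B'$ be generated over $B$ by the square roots of the conjugates of $a$. By (a) and \eqref{val}, these conjugates are independent in $B^*/B^{*\ell}$ for every $\ell \mid M'$. As $[B':B]$ is a power of $2$, Kummer theory gives $\Gal(F_a/B') \cong \mu_{M'}^n$.

Fix $\alpha$ with $\alpha^{M'}=a$. For $\xi \in \mu_{M'}$, let $u \in \Gal(F_a/B')$ multiply $\alpha$ by $\xi$ and fix the $M'$-th roots of the other conjugates of $a$. Put $\sigma=\sigma_0u$. Then
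$$ \sigma^n=\sigma_0^n \prod_{i=0}^{n-1} \sigma_0^{-i}u\sigma_0^{i}, $$
where the factors in the product commute. Those with $0<i<n$ fix $\alpha$, because $\sigma_0^i(\alpha)$ is a root of another conjugate of $a$. Therefore $\sigma^n(\alpha)=\sigma_0^n(\xi)\,\sigma_0^n(\alpha)$.

Since $\sigma_0^n(\alpha)/\alpha \in \mu_{M'}$, we can choose $\xi$ so that $\sigma^n(\alpha)=\zeta_{M'}\alpha$. Then $\sigma^n$ moves $\alpha^{M'/\ell}$ for every $\ell \mid M'$. On $B'$ the automorphism $\sigma$ agrees with $\sigma_0$, so it acts as an $n$-cycle and $\sigma^n$ moves $\sqrt{a}$. Thus $\sigma$ is good.
\end{proof}

Now let $f$ be as in Theorem \ref{poly}, let $\theta$ be a root of $f$, and put $K=\Q(\theta)$. By hypothesis $K$ has an inert prime. If $p \nmid \disc f$ is inert and $\theta-j$ is a primitive root modulo $p$, then $f(X+j)$ is primitive modulo $p$. We have $\Nm(\theta-j)=(-1)^nf(j)$. By Dedekind's factorization theorem, every prime factor $q$ of $f(j)$ with $q \nmid M\disc f$ marks $\theta-j$.

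We use the classical fact that, for a fixed integer $c \neq 0$, the equation
\begin{equation}
\label{super}
f(j)=cy^\ell
\end{equation}
has finitely many integer solutions if $\ell \ge 3$, and also if $\ell=2$ and $n \ge 3$ \cite[Theorems 6.1 and 6.2]{ST}.

If $\theta-j$ fails condition (a) at $\ell$, then \eqref{super} holds with $c$ an $\ell$-th power free integer whose prime factors divide $M\disc f$. This leaves finitely many $j$.

If it fails condition (b), then by the Chebotarev theorem $\Nm(\theta-j)$ is a square in $\Kt$. So \eqref{super} holds with $\ell=2$ and $c$ in a finite set, which leaves finitely many $j$ when $n \ge 3$. When $n=2$, an integer that is a square in $K$ but not in $\Q$ is a nonresidue modulo every large inert prime. In this case $f(j)$ must itself be a square, and as $\disc f \neq 0$ this again happens for finitely many $j$.

Hence $\theta-j$ is admissible for all but finitely many $j$. The case $\ell=3$ of \eqref{super} also shows that the largest prime factor of $f(j)$ tends to infinity with $|j|$. From any infinite set of integers we can therefore choose $j_1,\ldots,j_C$ successively so that the $\theta-j_i$ are admissible and satisfy the hypothesis of Lemma \ref{marks}(i). By Theorem \ref{inert}, one of the $f(X+j_i)$ is primitive modulo infinitely many primes. So the set of exceptional $j$ is finite. \qed

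\section{The proof of Theorem \ref{abelian}}
\label{pfabelian}

Let $P_1,\ldots,P_r \in \Gamma$, with $r=40g^4$, be linearly independent over $\End(A_{\overline{k}})$. Put $m=2g+1$, and let $\Gamma'$ be generated by $P_1,\ldots,P_m$. Recall that $\Gamma$ is finitely generated, by the Mordell--Weil theorem. We write $\mathbf{P}$ for the Haar probability measure on $\Gal(\overline{k}/k)$.

For a subgroup $\Lambda \subseteq A(k)$ and an integer $e \ge 1$, let $e^{-1}\Lambda$ be the group of points $Z \in A(\overline{k})$ with $eZ \in \Lambda$. Define
$$ \CC_\ell(\Lambda)=\{ \sigma \in \Gal(\overline{k}/k) : (\sigma-1)(\ell^{-1}\Lambda) \neq A[\ell] \}. $$
This set is stable under conjugation. Membership in it depends only on the action of $\sigma$ on $k(\ell^{-1}\Lambda)$, a field that is unramified outside $\ell$ and the primes of bad reduction. Note that $\CC_\ell(\Gamma) \subseteq \CC_\ell(\Gamma')$.

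Let $\p \nmid \ell$ be a prime of good reduction with Frobenius element $\sigma$. The map $\ell Z \mapsto \sigma Z-Z$ induces an isomorphism
$$ A(\F_\p)/\ell A(\F_\p) \cong A[\ell]/(\sigma-1)A[\ell], $$
since it is injective and both sides have order $|A(\F_\p)[\ell]|$. So $\ell$ divides $[A(\F_\p):\Lambda_\p]$ if and only if $\sigma \in \CC_\ell(\Lambda)$. By the Chebotarev theorem, $\Delta(y)$ exists and is the measure of
$$ \mathcal{E}_y = \Gal(\overline{k}/k) \setminus \bigcup_{\ell \le y}\CC_\ell(\Gamma). $$

\begin{lema}
\label{kummer}
There is an integer $y_0 \ge 4$ such that, for all $\ell>y_0$,
$$ \mathbf{P}(\CC_\ell(\Gamma')) \le 2\ell^{-2}, \qquad \mathbf{P}(\mathcal{E}_{y_0} \cap \CC_\ell(\Gamma')) \le 2\ell^{-2}\Delta(y_0). $$
\end{lema}

\begin{proof}
By independence, the point $P=(P_1,\ldots,P_m)$ generates a Zariski dense subgroup of $A^m$. The theorem of Ribet and Bertrand (\cite{Ri}, \cite[Theorem 1]{Be}) then gives a constant $c$ such that, for every $e \ge 1$, the Kummer map $\tau \mapsto \tau(P/e)-P/e$ sends $\Gal(\overline{k}/k(A[e]))$ onto a subgroup of index at most $c$ in $A[e]^m$. Take $y_0 \ge \max(c,4)$, and let $e_0$ be the product of the primes up to $y_0$.

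Let $\ell>y_0$, and choose $Z_i$ with $\ell Z_i=P_i$. Taking $e=\ell e_0$, we see that $\tau \mapsto (\tau Z_i-Z_i)_{i \le m}$ maps $\Gal(\overline{k}/k(A[e]))$ onto $A[\ell]^m$. The field $E=k(A[e],e_0^{-1}\Gamma)$ has degree prime to $\ell$ over $k(A[e])$, so the map is still surjective on $\Gal(\overline{k}/E)$. For $\tau$ in this group and any $\sigma$,
$$ \tau\sigma Z_i-Z_i=(\sigma Z_i-Z_i)+(\tau Z_i-Z_i). $$
Hence $(\sigma Z_i-Z_i)_{i \le m}$ is uniformly distributed in $A[\ell]^m$ as $\sigma$ runs over any coset of $\Gal(\overline{k}/E)$.

If $\sigma \in \CC_\ell(\Gamma')$, these $m$ vectors lie in one of the at most $2\ell^{2g-1}$ hyperplanes of $A[\ell]$. On each coset this has probability at most $2\ell^{2g-1-m}=2\ell^{-2}$. Since $\mathcal{E}_{y_0}$ is a union of cosets, both bounds follow.
\end{proof}

The function $\Delta$ is nonincreasing, and for $y \ge y_0$ the lemma gives
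$$ \Delta(y) \ge \Delta(y_0)\Big( 1-\sum_{\ell>y_0} 2\ell^{-2} \Big) \ge \frac{\Delta(y_0)}{2}. $$
This proves the last assertion of the theorem. It remains to show that, for a fixed integer $y \ge y_0$, the primes $\p$ for which $[A(\F_\p):\Gamma_\p]$ has a prime factor $\ell>y$ have upper density at most $2/y$. Put
$$ \kappa=8g^2+2g, \qquad \eta=\frac{1}{2\kappa}, $$
and consider the primes with $\Nm\p \le x$.

Suppose first that $y<\ell \le x^\eta$. The field $F=k(\ell^{-1}\Gamma')$ has degree at most $\ell^{4g^2+2gm}=\ell^\kappa$ over $k$. By Lemma \ref{kummer}, the image $\CC$ of $\CC_\ell(\Gamma')$ in $\mathcal{G}=\Gal(F/k)$ has at most $2\ell^{\kappa-2}$ elements. Under GRH, the number of unramified $\p$ with Frobenius class in $\CC$ is
$$ \frac{|\CC|}{|\mathcal{G}|}\Big( \li(x)+O\big( x^{1/2}( \log|\disc F|+[F:\Q]\log x ) \big) \Big) $$
by \cite[Th\'eor\`eme 4]{Se}. Our description of the ramification gives $\log|\disc F| \ll [F:\Q]\log\ell$ (see \cite[\S 1]{Se}). So $\ell$ divides the index for at most
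$$ 2\ell^{-2}\li(x)+O(\ell^{\kappa-2}x^{1/2}\log x) $$
primes $\p$, including the $O(1)$ ramified ones. Summing over $\ell$ gives at most $(2/y)\li(x)+O(x^{1-\eta}\log x)$.

Suppose finally that some $\ell>x^\eta$ divides the index. By the Weil bound,
$$ |\Gamma_\p| \le (1+\sqrt{x})^{2g}x^{-\eta} \le 4^gx^{g-\eta}. $$
Every proper algebraic subgroup of $A$ is killed by a nonzero element of $\End(A_{\overline{k}})$. The group generated by $P_1,\ldots,P_r$ therefore satisfies the hypothesis of Theorem \ref{size}, and the number of such $\p$ is
$$ \ll x^{(g-\eta)(\frac1g+\frac2r)}. $$
Since $r \ge 32g^4+8g^3=2g^2/\eta$, the exponent is strictly smaller than $1-\eta/g+2g/r \le 1$. These primes thus have density zero. Letting $y$ tend to infinity completes the proof. \qed

\end{document}
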